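\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{On the smooth realization of formal conjugacies\\ between analytic vector fields in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove that every formal conjugacy between two real analytic vector fields with an isolated zero in the plane is the Taylor series of a $C^\infty$ conjugacy, however degenerate the zero may be. The same holds for orbital equivalences. As an application, we show that being a center is a formal invariant of an arbitrary monodromic singular point. We also show that, in every dimension at least three, formally conjugate analytic vector fields with an isolated zero need not be $C^2$ conjugate.

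\medskip
\noindent 2020 Mathematics Subject Classification 34C20, 37C15, 34M40.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

This paper compares the formal and the smooth classification of singular points of real analytic vector fields. We show that they agree for isolated singular points in the plane, and we draw consequences for the center problem.

Let $X$ and $Y$ be germs of vector fields vanishing at $0\in\R^n$. A \emph{conjugacy} from $X$ to $Y$ is a germ of diffeomorphism $\Phi$ of $(\R^n,0)$ with $\Phi^*Y=X$. An \emph{orbital equivalence} is a germ $\Phi$ with $\Phi^*Y=UX$ for a non-vanishing function $U$. Using formal power series instead of germs, we obtain the notions of \emph{formal} conjugacy and \emph{formal} orbital equivalence.

By the theorems of Sternberg \cite{St} and Chen \cite{Ch}, formally conjugate smooth vector fields are smoothly conjugate when the singular point is hyperbolic. Takens \cite{Ta} and Belitskii \cite{Be} treated singular points with one zero eigenvalue or one pair of imaginary eigenvalues, under non-flatness conditions. For degenerate singular points in the plane, Dumortier \cite{Du} proved that a finite jet determines the topological type, provided that a {\L}ojasiewicz inequality holds and that there is a characteristic orbit; see also \cite{DRR}. Some such hypothesis is needed for smooth vector fields, because a flat perturbation can turn a center into a focus.

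For analytic vector fields this example is not available. Formal conjugacies between them may diverge, as Euler's field $x^2\del_x+(y-x^2)\del_y$ shows. The natural question is therefore whether every formal conjugacy between analytic vector fields is the Taylor series of a smooth one. The corresponding statement for solutions of analytic equations without derivatives is a theorem of Tougeron \cite{To}. For equivalences of Levi non-flat real analytic hypersurfaces in $\C^2$ it was proved by Kossovskiy--Lamel--Stolovitch \cite{KLS}, who point out the contrast with vector fields, where the known theorem requires hyperbolicity. Related realization problems are studied by Cerveau--Garba Belko \cite{CG}. To our knowledge, the question has remained open for general singular points in the plane, even if one asks only for a homeomorphism between the phase portraits. Our main result answers it.

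\begin{trivlist}
\item {\bf Theorem A} (Theorem~\ref{thm:main}) {\it Let $X$ and $Y$ be germs of real analytic vector fields with an isolated zero at $0\in\R^2$. Every formal conjugacy from $X$ to $Y$ is the Taylor series of a $C^\infty$ conjugacy.}
\end{trivlist}

The difficulty appears after blowing up. At certain points of the exceptional divisor, a smooth conjugacy is determined, or almost determined, by its Taylor series. An elliptic or hyperbolic sector may join two such points, and the two local conjugacies must then agree across the sector. They agree up to a flat error for formal reasons, and we have to use analyticity to remove this error.

We use the sectorial normalization of saddle-nodes \cite{HKM,MR}, and we reduce the time variable to a linear equation as in the work of Teyssier \cite{Te}. Our uniqueness lemma is a variant of Ilyashenko's Phragm\'en--Lindel\"of theorems for cochains \cite{Il}. The sums of a real divergent series are in general not real, and we correct them by half of the Stokes transformation, which is \'Ecalle's idea of median summation \cite{Ec}. Flat terms are removed by the path method, as in Roussarie \cite{Ro}.

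\subsubsection*{Orbital equivalence and the center problem}

The same method applies to orbital equivalences.

\begin{trivlist}
\item {\bf Theorem B} (Theorem~\ref{thm:orb} and Corollary~\ref{cor:center}) {\it For $X$ and $Y$ as in Theorem~A, every formal orbital equivalence is the Taylor series of a $C^\infty$ orbital equivalence. In particular, an analytic vector field which is formally orbitally equivalent to an analytic center is a center.}
\end{trivlist}

The last assertion goes back to Poincar\'e and Lyapunov when the linear part is a rotation. Nilpotent centers were analyzed by Berthier--Moussu \cite{BM}. Theorem~B makes no assumption on the linear part or on the reduction of singularities.

\subsubsection*{Higher dimensions}

The restriction to the plane is necessary.

\begin{trivlist}
\item {\bf Theorem C} (Theorem~\ref{thm:three}) {\it For every $n\geq3$, there are two analytic vector fields with an isolated zero at $0\in\R^n$ which are formally conjugate but not $C^2$ conjugate.}
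\end{trivlist}

\subsection*{Notations and conventions}

Smooth means $C^\infty$. Formal conjugacies and formal orbital equivalences have real coefficients. A zero is isolated if it is isolated among the real zeros. Real analytic objects are extended to the complex domain without change of notation. Composition of maps is often written as a product. We write $O(r^\infty)$ for a quantity which is $O(r^n)$ for every $n$.

For a vector field $Z$ and a function $f$, the map $\Fl_Z^f$ moves each point $P$ along the flow of $Z$ for the time $f(P)$. It satisfies
\begin{equation}\label{eq:shift}
D(\Fl_Z^f)\,Z=(1+Zf)\,Z\circ\Fl_Z^f .
\end{equation}
If $Z$ and $f$ are formal and vanish at the origin, then $\Fl_Z^f$ is a formal diffeomorphism tangent to the identity.

\section{Preliminaries}

We collect the tools that we need. A general reference is \cite{IY}.

\subsubsection*{Reduction of singularities}

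Let $X$ be analytic, with an isolated zero at $0\in\R^2$. The common factor of its components has no real branch. We resolve this factor and apply Seidenberg's theorem \cite{Se}. This gives a non-empty sequence of blow-ups at real points, $M\to(\R^2,0)$, whose exceptional divisor $D$ has normal crossings and the following properties.

Near each real point of $D$ we have $X=mX_0$, where $m$ is a monomial in the local equations of the branches of $D$. The analytic field $X_0$ is either non-zero, or has an isolated \emph{reduced} singularity. The latter means that either exactly one eigenvalue is zero (a \emph{saddle-node}), or both are non-zero and their ratio is not a positive rational number. The non-invariant components of $D$, called \emph{dicritical}, are disjoint, and $X_0$ is everywhere transverse to them.

A reduced singularity has exactly two formal separatrices, which are smooth and transverse. For a saddle-node, the one tangent to the kernel of the linear part is called \emph{weak}, and the other \emph{strong}. At a real singular point the eigenvalues are real, since a real invariant branch of $D$ passes through it. Thus each real point of $D$ has one of the following types:
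\begin{itemize}\setlength\itemsep{0pt}
\item[(R)] a regular point of $X_0$ which lies on no dicritical component;
\item[(H)] a hyperbolic saddle at a corner of $D$;
\item[(H$'$)] a hyperbolic saddle at a smooth point of $D$;
\item[(T)] a point of a dicritical component;
\item[(N)] a node with irrational ratio of eigenvalues;
\item[(W)] a saddle-node whose weak separatrix is a branch of $D$;
\item[(S)] a saddle-node whose weak separatrix is not a branch of $D$.
\end{itemize}

Cutting $M$ along $D$ gives a surface with corners $M_+$. Its interior is a punctured neighborhood of $0$, and its boundary $\Gamma$ is a topological circle. Points of $\Gamma$ inherit the above types.

A \emph{$D$-formal function} near a point of $D$ is a compatible sequence of holomorphic functions modulo the powers of the ideal of $D$, on a fixed complex neighborhood. For example, if $D=\{y=0\}$, it is a series $\sum f_n(u)y^n$ whose coefficients converge on a common disc. Its germ at a point is determined by its Taylor series there. By Borel's lemma, a real $D$-formal function is the expansion along $\Gamma$ of a smooth function on $M_+$.

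\subsubsection*{Flat and tempered functions}

On a half-line, a half-plane or a quadrant, let $r$ be the product of the coordinates which define the boundary. A smooth function on the interior is \emph{tempered} if each of its derivatives is $O(r^{-K})$ for some $K$. It is \emph{flat} if each derivative is $O(r^\infty)$. These conditions are understood locally near the boundary. The inverse of a blow-up has derivatives of polynomial growth, so a function on $M_+$ which is flat along $\Gamma$ descends to a smooth function on $\R^2$ which is flat at $0$.

\begin{lem}\label{lem:flat}
\begin{enumerate}
\item[(i)] A tempered function which is $O(r^\infty)$ is flat.
\item[(ii)] Let $\kappa$ be a tempered map into a Euclidean space of the same dimension, such that $1/\det D\kappa$ is tempered. If $\kappa_1-\kappa$ is flat, there is a unique germ $\Psi$ along the boundary such that $\Psi-\id$ is flat and $\kappa\Psi=\kappa_1$.
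\end{enumerate}
\end{lem}
\begin{proof}
For (i), use the inequality $|Df|\leq C(h^{-1}\sup|f|+h\sup|D^2f|)$ on balls of radius $h=r^n$, and induction. For (ii), the quantitative inverse function theorem gives $n$ and $n'$ such that $\kappa$ is injective on the ball of radius $r(P)^n$ about $P$, with image containing the ball of radius $r(P)^{n'}$ about $\kappa(P)$. This defines $\Psi=\id+O(r^\infty)$. It is tempered by implicit differentiation, and (i) applies.
\end{proof}

\subsubsection*{Summable series}

Fix an integer $k\geq1$. For $j\in\mathbb Z/2k$, put
$$V_j=\Big\{0<|u|<\delta,\quad \frac{j\pi}k-\eps<\arg u<\frac{(j+1)\pi}k+\eps\Big\}.$$
Let $\Delta$ be a polydisc about $0$ in some further variables. We allow $\delta$, $\eps$ and $\Delta$ to shrink. We call $\hat f\in\mathcal O(\Delta)[[u]]$ \emph{summable} if it is the uniform asymptotic expansion of holomorphic functions $f_j$ on $V_j\times\Delta$ such that
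\begin{equation}\label{eq:jump}
f_{j+1}-f_j=O\big(\exp(-c|u|^{-k})\big),\qquad c>0.
\end{equation}
This is $k$-summability in the directions which bisect the $V_j$.

We recall the standard facts \cite{Ba,MR}. By the Ramis--Sibuya theorem, bounded holomorphic functions satisfying \eqref{eq:jump} have a common asymptotic expansion. By Watson's lemma, the \emph{sums} $f_j$ are determined by $\hat f$. Summability is preserved by algebraic operations, differentiation, integration, division by a coordinate when this is formally possible, and the implicit function theorem. It is also preserved by substitution of real summable changes of variables which preserve $\{u=0\}$. Formal identities between summable series hold for their sums.

\begin{lem}\label{lem:conv}
If $\hat f=\sum\hat f_n(u)y^n$ is summable and every $\hat f_n$ converges, then $\hat f$ converges.
\end{lem}
\begin{proof}
All sums of $\hat f_n$ coincide. Hence all sums of $\hat f$ coincide, and they define a bounded holomorphic function for $u\neq0$. It extends across $u=0$.
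\end{proof}

\begin{thm}[Hukuhara--Kimura--Matuda \cite{HKM}, Martinet--Ramis \cite{MR}]\label{thm:HKM}
Let $X_0$ be a real analytic saddle-node. After multiplying $X_0$ by a real analytic unit, there are real analytic coordinates $(u,y)$, and a real summable diffeomorphism $\hat N$ preserving $u$, which conjugates $X_0$ to
\begin{equation}\label{eq:Z}
Z=a(u)\del_u+y\del_y,
\end{equation}
where $a(u)=\pm u^{k+1}/(1+\mu u^k)$ and $\mu\in\R$.
\end{thm}

We use the model \eqref{eq:Z} for two more types, with a convergent $\hat N$. For type (N) we take $a=\lambda u$, with $\lambda>0$ irrational, by Poincar\'e's linearization theorem. For type (T) we take $a=0$. Here $\{y=0\}$ is the dicritical component, and we move one factor $y$ from $m$ to $X_0$. Accordingly, we allow arbitrary integer exponents in $m$. In all cases $\hat N$ takes the branches of $D$ to coordinate axes.

\subsubsection*{A Phragm\'en--Lindel\"of lemma}

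For positive real numbers $R$, $k$ and a fixed small $\eps$, put
$$Q_R=\{\re\zeta\geq R(1+|\im\zeta|)^{1/2}\},\qquad \Lambda_k=\{-\pi/k-\eps\leq\im\zeta\leq\eps\}.$$

\begin{lem}\label{lem:half}
Let $f$ be a bounded $C^1$ function on $\{\re w\geq0\}$. Suppose that $f$ decreases faster than every exponential along a ray which runs from a boundary point into the interior. Let $\omega$ be convex and increasing on $[0,\infty)$, with $\omega(t)/t\to\infty$. If $\bar\del f=O(e^{-\omega(\re w)})$, then
$$f=O\big(|1+w|^2e^{-\omega(\re w)}\big).$$
If $\bar\del f=0$, then $f=0$.
\end{lem}
\begin{proof}
For $n\geq0$, let $\omega^*(n)=\sup_{t\geq0}(nt-\omega(t))$ and $h=fe^{nw}(1+w)^{-2}$. The integral of $|1+w'|^{-2}|w-w'|^{-1}$ over the half-plane is bounded uniformly in $w$. So the Cauchy transform $v$ of $\bar\del h$ satisfies $|v|\leq Ce^{\omega^*(n)}$, with $C$ independent of $n$.

The function $h-v$ is holomorphic, of exponential type, and bounded on the boundary and on the ray. The ray divides the half-plane into two sectors of opening less than $\pi$. By the Phragm\'en--Lindel\"of principle, $h-v$ is bounded, and hence bounded by its supremum on the boundary. Since $\omega^*(n)\geq-\omega(0)$, we obtain
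$$|f(w)|\leq C'|1+w|^2e^{\omega^*(n)-n\re w}.$$
Now take for $n$ a subgradient of $\omega$ at $\re w$. If $\bar\del f=0$, then $v=0$ and the estimate holds without the term $\omega^*(n)$. In this case let $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:PL}
Let $E$ be a $C^1$ function on $Q_R$ which is $O(e^{K\re\zeta})$, and which decreases faster than every exponential on the real axis. Suppose that $\bar\del E=e_1+e_2$, where $e_i=O(\exp(-ce^{k_i\re\zeta}))$ and $e_i=0$ on $\Lambda_{k_i}$, for some $c,k_1,k_2>0$. Then $E(\zeta)=0$ for all large real $\zeta$.
\end{lem}
\begin{proof}
We may assume that $k_1\leq k_2$. We apply Lemma~\ref{lem:half} three times to $f=Ee^{-K\zeta}$.

For large $R'$, the map $\zeta=w+R'(1+w)^{1/2}$ takes the half-plane into $Q_R$. It has bounded derivative, and $\re\zeta\geq\re w$. With $\omega(t)=ce^{k_1t}$, we find that $E=O(\exp(-e^{k\zeta}))$ on the real axis, for every $k<k_1$.

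Next choose $\alpha<k_1$ so close to $k_1$ that $\Lambda_{k_1}$ contains a strip $|\im\zeta-\vartheta|\leq\pi/2\alpha$ with the real axis in its interior. Use the variable $w=e^{\alpha(\zeta-i\vartheta)}-R'$. The real axis becomes a ray along which $f$ decreases faster than every exponential. Only $e_2$ contributes to $\bar\del f$, so we can take $\omega(t)=ct^{k_2/\alpha}$. It follows that $E=O(\exp(-c'e^{k_2\zeta}))$ on the real axis.

Finally, make the same substitution for a strip in $\Lambda_{k_2}\subset\Lambda_{k_1}$, with $\alpha<k_2$. Now $f$ is holomorphic, and so it vanishes.
\end{proof}

\section{Formal conjugacies}

\subsection{The statement of the main theorem}\label{sec:setup}

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be germs of real analytic vector fields with an isolated zero at $0\in\R^2$, and let $\hat\Phi$ be a formal diffeomorphism with $\hat\Phi^*Y=X$. Then there is a germ of smooth diffeomorphism $\Phi$, with Taylor series $\hat\Phi$, such that $\Phi^*Y=X$.
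\end{thm}

For later use, we set up the notation under the weaker assumption that $\hat\Phi^*Y=\hat UX$ for a formal unit $\hat U$. Fix a reduction $M$ of $X$. We pull $Y$ back by a Taylor polynomial of $\hat\Phi$ and divide it by a Taylor polynomial of $\hat U$. We may thus assume that $\hat\Phi-\id$, $\hat U-1$ and $Y-X$ vanish to any prescribed order.

Each blow-up lowers the order of tangency of a diffeomorphism to the identity by at most one. Hence $\hat\Phi$ lifts to a $D$-formal map, which is the identity modulo a high power of the ideal of $D$. Likewise $Y=mY_0$, where $Y_0\equiv X_0$ modulo a high power of this ideal. So $M$ also reduces $Y$, every point has the same type for $X$ and $Y$, and the integers $k$ at the saddle-nodes agree.

Choose a smooth diffeomorphism $B$ with Taylor series $\hat\Phi$. It lifts to $M_+$, and its expansion along $\Gamma$ is $\hat\Phi$.

\begin{defn}
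Suppose that $\hat U=1$. A \textbf{realization} along a subset of $\Gamma$ is a germ, along this subset, of a smooth map $\Phi$ of $M_+$ such that $B^{-1}\Phi-\id$ is flat and $\Phi^*Y=X$. An \textbf{end} is a point of $\Gamma$ whose type is neither (R) nor (H).
\end{defn}

A realization along all of $\Gamma$ descends to the required diffeomorphism. We construct one in three steps:
\begin{description}
\item[Step 1.] construct distinguished realizations at the ends of types (T), (N), (W) and (S);
\item[Step 2.] continue realizations through the hyperbolic saddles, and treat the case without ends;
\item[Step 3.] match the realizations which come from two consecutive ends.
\end{description}

\subsection{Step 1: realizations at the ends}\label{sec:ends}

Fix a point of type (T), (N), (W) or (S). Normalize $X_0$ and $Y_0$ as in Theorem~\ref{thm:HKM} and the paragraph after it. Let $\hat N_X$ and $\hat N_Y$ conjugate them to $Z=a\del_u+y\del_y$ and $\tilde Z=\tilde a\del_u+y\del_y$, respectively. At a node we label the two axes in the same way for both fields. The first lemma holds for any $\hat U$.

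\begin{lem}\label{lem:factor}
The normalizations can be chosen so that $\tilde Z=Z$ and
$$\hat N_Y\hat\Phi\hat N_X^{-1}=\Fl_Z^{\hat f},\qquad \hat f(0)=0.$$
Thus $\hat\Phi=\hat\Theta\circ\Fl_{X_0}^{\hat h}$, where $\hat\Theta=\hat N_Y^{-1}\hat N_X$ and $\hat h=\hat f\circ\hat N_X$. The series $\hat h$ is $D$-formal. The map $\hat\Theta$ converges for the types {\rm (T), (N), (W)}, and is summable for type {\rm (S)}.
\end{lem}
\begin{proof}
The map $\hat\Psi=\hat N_Y\hat\Phi\hat N_X^{-1}$ preserves $\{y=0\}$. Write $y\circ\hat\Psi=cye^{\hat f}$, with $\hat f(0)=0$. Then $\hat\Psi=\hat\Psi_1\circ\Fl_Z^{\hat f}$, where $\hat\Psi_1=(v,cy)$. The fields $\hat\Psi_1^*\tilde Z$ and $Z$ are proportional and both send $y$ to $y$. So they are equal, and $Zv=\tilde a(v)$.

Write $v=\sum v_n(u)y^n$. If $n$ is the least positive index with $v_n\neq0$, then
$$av_n'+nv_n=\tilde a'(v_0)v_n.$$
Let $i$ be the order of $v_n$. The coefficient of $u^i$ gives $\lambda i+n=\lambda$ for a node, and $n=0$ for the other types. Both are impossible, so $v=v(u)$.

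This series converges. For type (T), it is the restriction of $\hat\Psi$ to the dicritical component. Otherwise it is a formal conjugacy between non-zero analytic vector fields in one variable, and these always converge. We absorb $\hat\Psi_1$ into $\hat N_Y$ and into the coordinates used for $Y$. This gives the first assertion, and $\hat\Theta$ preserves $u$.

For types (T) and (N), the map $\hat\Theta$ converges, and $\hat h=\log(y\circ\hat\Phi/y)$ in the normalizing coordinates. So $\hat h$ is $D$-formal. For a saddle-node, $\hat\Theta$ is summable. The equation $X_0u=a(u)$ gives
$$u\circ\hat\Phi=u+a(u)\,b(u,\hat h),$$
where $b$ is analytic and $b(0,h)=h$. By the implicit function theorem, $\hat h$ is again $D$-formal. Hence $\hat\Theta$ is $D$-formal too. For type (W), we straighten the weak separatrix by an analytic translation of $y$, and apply Lemma~\ref{lem:conv}.
\end{proof}

\begin{lem}\label{lem:linear}
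Let $Z$ be the model of a saddle-node, let $p,q\in\mathbb Z$, and put $L=Z-q-pa(u)/u$. If $b$ is summable, then every formal power series $\sigma$ with $L\sigma=b$ is summable.
\end{lem}
\begin{proof}
Put $z=\int du/a(u)$. The coefficients of $y^n$ satisfy
\begin{equation}\label{eq:ode}
\Big(\frac d{dz}+n-q\Big)(u^{-p}\sigma_n)=u^{-p}b_n.
\end{equation}
For $n=q$, the series $\sigma_n$ is obtained by integration and is summable. For $n\neq q$, the formal solution is unique.

The image of $V_j$ under $z$ contains a domain $\Omega=\{\pm\im z>R-\eta|\re z|\}$ with $\eta>0$, and $\Omega$ contains the image of a smaller sector of the same kind. On $\Omega$, define
$$\sigma_{n,j}(z)=\int^z\Big(\frac{u(z)}{u(w)}\Big)^pe^{-(n-q)(z-w)}b_{n,j}(w)\,dw.$$
The path lies on a vertical translate of $\del\Omega$. It starts at $\re w=-\infty$ if $n>q$, and at $\re w=+\infty$ if $n<q$. On this path $|z-w|\leq C|\re(z-w)|$, and $|u(z)/u(w)|^{\pm1}\leq C(1+|z-w|)$. Cauchy's estimate gives $|b_{n,j}|\leq C\rho^{-n}$ for some $\rho>0$. Hence $\sigma_{n,j}$ solves \eqref{eq:ode} and is $O(\rho^{-n})$, uniformly in $n$.

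The overlap of two consecutive sectors is, in the variable $z$, a narrow sector about a real half-axis. There the difference $\sigma_{n,j+1}-\sigma_{n,j}$ is bounded, and solves \eqref{eq:ode} with $b_n$ replaced by a function which is $O(\rho^{-n}e^{-c|z|})$. If $e^{-(n-q)z}$ grows on the overlap, the difference equals the above integral taken from infinity inside the overlap, which is the only bounded solution. If it decays, we use variation of constants from a fixed point of the overlap. In both cases the difference is $O(\rho^{-n}e^{-c'|z|})$, uniformly in $n$.

Therefore the functions $\sum_{n\neq q}\sigma_{n,j}y^n$ are bounded for $|y|\leq\rho/2$ and satisfy \eqref{eq:jump}. Their common expansion is the unique formal solution.
\end{proof}

For the rest of this section we assume that $\hat U=1$.

\begin{prop}\label{prop:local}
The map $\hat\Phi$ converges at points of type {\rm (T), (N)} or {\rm (W)}, and is summable at points of type {\rm (S)}.
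\end{prop}
\begin{proof}
The normalizations take $X$ and $Y$ to $(m/g)Z$ and $(m/\tilde g)Z$. Here $m=u^py^q$, and the units $g,\tilde g$ are convergent for types (T) and (N), and summable for saddle-nodes. Define
\begin{equation}\label{eq:H}
\mathcal H(u,y,f)=m\int_0^f\frac{\tilde g}m\circ\Fl_Z^t\,dt,\qquad \sigma=\mathcal H(u,y,\hat f).
\end{equation}
The series $\mathcal H$ is convergent, respectively summable, and $\del_f\mathcal H(0)\neq0$. Differentiation gives
$$Z(\sigma/m)=(1+Z\hat f)\,\frac{\tilde g}m\circ\Fl_Z^{\hat f}-\frac{\tilde g}m.$$
By \eqref{eq:shift}, the map $\Fl_Z^{\hat f}$ conjugates $(m/g)Z$ to $(m/\tilde g)Z$ if and only if
\begin{equation}\label{eq:hom}
L\sigma=g-\tilde g,\qquad L=Z-q-pa/u.
\end{equation}

For a node, $L$ multiplies $u^iy^n$ by $\lambda(i-p)+n-q$, which tends to infinity with $i+n$. So $\sigma$ converges. For type (T), $L$ multiplies the coefficient of $y^n$ by $n-q$, and the coefficient of $y^q$ converges because $\hat f$ is $D$-formal. So $\sigma$ converges here too. For a saddle-node, $\sigma$ is summable by Lemma~\ref{lem:linear}.

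By the implicit function theorem, the same conclusions hold for $\hat f$, and hence for $\hat\Phi$. For type (W), Lemma~\ref{lem:conv} then gives convergence.
\end{proof}

Along the set of points of type (T), (N) or (W), we use the sum of $\hat\Phi$ as our realization. We call these ends \emph{convergent}.

Now fix a point of $\Gamma$ of type (S). Here $D=\{u=0\}$ and $q=0$, and we may assume that $M_+=\{u\geq0\}$. We speak of a \emph{node side} if $a(u)>0$ for $u>0$, and of a \emph{saddle side} otherwise. The real primitive $z=\int du/a$ tends to $-\infty$ on a node side, and to $+\infty$ on a saddle side. The subscripts $+$ and $-$ will denote sums on $V_0$ and $V_{-1}$. For a real series, these are complex conjugate to each other. Both are defined on the sector $V=V_0\cap V_{-1}$ about the positive axis.

Let $g_0(u)$ be a Taylor polynomial of high degree of $g(u,0)$. By \eqref{eq:ode}, the equation $L\sigma=g-g_0$ has a real formal solution with $\sigma(0)=0$. By Lemma~\ref{lem:linear}, \eqref{eq:H} and \eqref{eq:hom}, there is thus a real summable conjugacy $\hat F_X$ from $X$ to
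$$X_*=\frac{u^p}{g_0(u)}Z.$$
Then $\hat F_Y=\hat F_X\hat\Phi^{-1}$ is a real summable conjugacy from $Y$ to $X_*$. The functions
$$I=ye^{-z(u)},\qquad t=\int\frac{g_0\,du}{u^pa}$$
are real for $u>0$ and real $y$, and they satisfy $X_*I=0$ and $X_*t=1$.

We define a group $G$ of maps $\gamma(I,t)=(\gamma_1(I),t+\gamma_2(I))$. On a node side, it consists of the translations $(I+c,t)$, where $c\in\C$. On a saddle side, it consists of the holomorphic germs at $I=0$ with $\gamma_1=I+O(I^2)$ and $\gamma_2=O(I)$. For $\gamma\in G$, let $S_\gamma$ send $(u,y)$ to the image of $(u,e^z\gamma_1(I))$ under the flow of $X_*$ for the time $\gamma_2(I)$. Then
$$(I,t)\circ S_\gamma=\gamma\circ(I,t).$$
So $S_\gamma$ preserves $X_*$. Moreover, $S_\gamma-\id$ is exponentially small on $V\times\Delta$, and $S_\gamma S_{\gamma'}=S_{\gamma\gamma'}$. On a saddle side, the same formula applies to real smooth $\gamma$ with $\gamma_1=I+O(I^2)$ and $\gamma_2=O(I)$. It gives a smooth symmetry of $X_*$ on $\{u\geq0\}$, with $S_\gamma-\id$ flat.

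\begin{lem}
Every holomorphic symmetry $S$ of $X_*$ on $V\times\Delta$ which is asymptotic to the identity equals $S_\gamma$ for a unique $\gamma\in G$.
\end{lem}
\begin{proof}
Expansion in $y$ shows that each holomorphic first integral has the form $\sum c_nI^n$. This applies to $t\circ S-t$ and $I\circ S-I$. The functions $t\circ S-t$ and $e^z(I\circ S-I)$ are asymptotic to zero. On a node side, this allows no term in the first series, and only $n=0$ in the second. On a saddle side, it allows $n\geq1$ in the first and $n\geq2$ in the second. Finally, a map asymptotic to the identity is determined by its composition with $(I,t)$.
\end{proof}

In particular, $F_{X,-}=S_\gamma F_{X,+}$ for some $\gamma\in G$, and complex conjugation gives $\bar\gamma=\gamma^{-1}$. The average $\gamma_0=\frac12(\id+\gamma)$ lies in $G$ and satisfies $\bar\gamma_0\gamma=\gamma_0$. So $F_X=S_{\gamma_0}F_{X,+}$ is a real conjugacy from $X$ to $X_*$. It is holomorphic on $V\times\Delta$ with expansion $\hat F_X$, and hence smooth on $\{u\geq0\}$. Define $F_Y$ in the same way. Then
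$$\Phi_\pm=F_Y^{-1}S_{\beta_\pm}F_X,\qquad \beta_\pm\in G,\qquad \beta_-=\bar\beta_+.$$

Let $\hat G=G$ on a node side. On a saddle side, let $\hat G$ be the group defined like $G$ with formal series in $I$. It is an inverse limit of unipotent groups, so each element has a unique square root. Put
$$\chi=\beta_+^{-1}\beta_-,\qquad \hat\beta=\beta_+\chi^{1/2}.$$
The conjugate of $\hat\beta$ is $\beta_-\chi^{-1/2}=\hat\beta$, so $\hat\beta$ is real.

\begin{defn}
If $\hat\beta\in G$, let $\beta=\hat\beta$. Otherwise, let $\beta=(\beta_1(I),t+\beta_2(I))$ be any real smooth germ with Taylor series $\hat\beta$. We call
$$\Phi_\beta=F_Y^{-1}S_\beta F_X$$
a \textbf{median realization}.
\end{defn}

By construction, $\Phi_\beta$ is a realization. If $\chi=\id$, it equals $\Phi_+$. This completes Step~1.

\subsection{Step 2: passage through saddles}

A \emph{transversal} is an analytic curve $\Sigma$ transverse to $\Gamma$ at a point of type (R), with an analytic parameter $x\geq0$. Near $\Sigma$ we have \emph{flow coordinates} $\kappa_X=(x,t)$, defined by $Xx=0$, $Xt=1$ and $t|_\Sigma=0$. The function $x$ is holomorphic, and $t$ is meromorphic with poles along $D$. We define $\kappa_Y$ similarly.

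A \emph{skew map} is a map of the form
$$A(x,t)=(\varphi(x),t+s(x)).$$
To a map $\Phi$ defined near $\Sigma$ we associate the skew map $A_\Phi$ given by $(\varphi,s)=\kappa_Y\circ\Phi|_\Sigma$. If $\Phi$ is a conjugacy, then $\kappa_Y\Phi=A_\Phi\kappa_X$, so $A_\Phi$ determines $\Phi$. We call $A$ \emph{admissible} if it is real and $A-A_B$ is flat. The skew map of a realization is admissible.

A \emph{chain} is a compact arc in $\Gamma$ which contains no end, with transversals $\Sigma_1,\Sigma_2$ at its endpoints. We allow it to be a loop going once around $\Gamma$, in which case we keep its two endpoints distinct. Continuing the flow coordinates along the chain gives the \emph{passage map} from the coordinates at $\Sigma_1$ to those at $\Sigma_2$. It is a skew map
$$\Pi_X(x,t)=(P_X(x),t-\theta_X(x)),$$
where $P_X$ is the transition map and $\theta_X$ is the transition time.

\begin{lem}\label{lem:extend}
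The passage maps and their inverses are tempered. Every admissible skew map $A$ at $\Sigma_1$ comes from a unique realization along the chain. The skew map of this realization at $\Sigma_2$ is $\Pi_YA\Pi_X^{-1}$.
\end{lem}
\begin{proof}
We will use only that $X=mX_0$ with $X_0$ smooth, and that $\tilde X=B^*Y$ differs from $X$ by a flat field.

At a corner, up to the sign of $X_0$, the boundary coordinates satisfy $c\leq X_0u/u\leq C$ and $c\leq-X_0y/y\leq C$, with $c>0$. So the orbit starting at $x\in\Sigma_1$ passes each corner in $X_0$-time $O(|\log x|)$. Along the whole chain, $r$ stays between two fixed positive powers of $x$.

Derivatives of the flow of $X_0$ grow at most exponentially in time. Therefore, in each chart, the $X_0$-flow coordinates and their inverse have derivatives bounded by powers of $1/r$. The time for $X$ is obtained by integrating $1/m$. It follows that $\kappa_X$, continued along the chain, is tempered, and so is the reciprocal of its Jacobian. The same holds for $\tilde\kappa=\kappa_YB$, the flow coordinates of $\tilde X$. This also proves the first assertion.

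The difference $A\kappa_X-\tilde\kappa$ is flat on $\Sigma_1$. Its derivative along $X$ is $(\tilde X-X)\tilde\kappa$, which is flat. Integrating along orbits, we see that the difference is $O(r^\infty)$. By Lemma~\ref{lem:flat} it is flat, and there is a unique $\Psi$ with $\Psi-\id$ flat and $\tilde\kappa\Psi=A\kappa_X$. The required realization is $B\Psi$.
\end{proof}

\begin{lem}\label{lem:free}
Choose transversals on both sides of a point of type {\rm (H$'$)}, close to this point. Any two admissible skew maps on them come from a realization along the arc between them.
\end{lem}
\begin{proof}
Choose coordinates in which $M_+=\{u\geq0\}$, the separatrices are the axes, and $X=u^pX_0$. Write $B^*Y=u^p(X_0+W)$, where $W$ is flat in $u$. By the stable manifold theorem, the second separatrix of $X_0+W$ is smooth. It is the graph of a flat function of $u$, since its Taylor series is a formal separatrix of $X_0$. After a flat change of $B$, we may assume that it is $\{y=0\}$. Then $W=w_1u\del_u+w_2y\del_y$, with $w=(w_1,w_2)$ flat in $u$.

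We first make $W$ flat along $\{y=0\}$ as well. Put $X_\tau=u^p(X_0+\tau W)$, for $0\leq\tau\leq1$. We look for a field $E_\tau=v_1u\del_u+v_2y\del_y$, flat in $u$, with
$$[X_\tau,E_\tau]\equiv u^pW\pmod{y^\infty}.$$
This equation has the form $(X_0+\tau W)v+\mathsf Mv\equiv w$, with a smooth matrix $\mathsf M$. Expanding in $y$, we get a sequence of systems
$$u\,\frac{dv^{(n)}}{du}=\mathsf M_n(u,\tau)v^{(n)}+b_n(u,\tau),$$
in which $\mathsf M_n$ is smooth, and $b_n$ is flat once the previous coefficients are. A fundamental matrix of such a system is tempered, with tempered inverse. So variation of constants from $u=0$ gives a flat solution, smooth in $\tau$. Borel's lemma with parameters now gives $E_\tau$.

Compose $B$ with the time one map of $E_\tau$. This is a flat change of $B$, after which $B^*Y-X$ is flat along both axes. Now apply the proof of Lemma~\ref{lem:extend} separately in the two quadrants $\{u\geq0,\ \pm y\geq0\}$, starting from the two given skew maps. The two corrections $\Psi$ agree with the identity to infinite order along $\{y=0\}$. So they fit together smoothly.
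\end{proof}

The next lemma uses analyticity. For the transition map it is due to Dulac \cite{Dul} and Ilyashenko; see \cite[\S24]{IY}. For the transition time, compare Marde\v si\'c--Saavedra \cite{MS}. A \emph{Dulac expansion} is an asymptotic expansion $\sum x^{\nu_j}p_j(\log x)$ as $x\to0^+$, with polynomials $p_j$ and real exponents $\nu_j$ increasing to infinity.

\begin{lem}\label{lem:dulac}
In the charts $\zeta=-\log x$, the functions $P_X$ and $\theta_X$ extend holomorphically to some $Q_R$, with
$$P_X(\zeta)=\lambda\zeta+c+O(e^{-\nu\re\zeta}),\qquad \theta_X(\zeta)=O(e^{K\re\zeta}),$$
where $\lambda,\nu>0$ and $c\in\R$. In the chart $x$, both have Dulac expansions, which may be differentiated term by term. The same holds for $Y$.
\end{lem}
\begin{proof}
These properties are stable under composition of passage maps, and they are clear for chains without corners. So consider one saddle. After straightening the separatrices, linearizing along them and rescaling, the orbits satisfy
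$$y\frac{du}{dy}=-\alpha u(1+uy\,b(u,y)),\qquad \alpha>0,$$
where $b$ is small on the bidisc of radius $2$. Along orbits, $dt=u^{-p}y^{-q}g\,du/u$ with $g$ holomorphic. We use the transversals $\{y=1\}$ and $\{u=1\}$.

Lift the path $u=e^{-s\zeta}$, with $s$ decreasing from $1$ to $0$, starting at $y=1$. Write $y=e^{-\eta}$. As long as $|\eta-(1-s)\zeta/\alpha|\leq\frac12$, we have $|uy|\leq2e^{-\nu_0\re\zeta}$, where $\nu_0=\min(1,1/\alpha)$. The equation then gives
$$\eta-(1-s)\zeta/\alpha=O(|\zeta|e^{-\nu_0\re\zeta}).$$
Since $|\zeta|=O((\re\zeta)^2)$ on $Q_R$, the lift exists for all $s$ when $R$ is large. This proves the estimate for $P_X$. Integrating $dt$ along the lift gives the estimate for $\theta_X$.

The expansion of $P_X$ is Dulac's theorem. For $\theta_X$, let $u(x,y)$ be the solution with $u(x,1)=x$, and let $\theta_1(x,y)$ be the time it takes to reach the level $y\in(0,1]$. For $|x|\leq cy^\alpha$, with $c$ small, the quotient $u/(xy^{-\alpha})$ is holomorphic in $x$, and bounded with bounded inverse. Hence $u$ and $x^p\theta_1$ are holomorphic on this disc, and bounded by a fixed power of $1/y$. Their Taylor coefficients in $x$ are computed recursively by quadratures. So they are finite sums of terms $y^\beta(\log y)^l\,h(y)$, with $h$ analytic.

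Now take $y=x^{1/(1+\alpha)}$, so that $xy^{-\alpha}=y$. By Cauchy's estimate, the $n$-th Taylor remainder is $O(y^{n-K})$. Thus $u_1=u(x,y)\sim y$ and $\theta_1(x,y)$ have Dulac expansions. Apply the same argument to the rest of the orbit, starting from the other transversal. It expands the remaining time in terms of $P_X(x)$ and $u_1$, with small parameter $P_X(x)u_1^{-1/\alpha}\sim y$. This gives the expansion of $\theta_X$. Termwise differentiation follows from temperedness and the interpolation inequality used in Lemma~\ref{lem:flat}.
\end{proof}

\begin{prop}\label{prop:loop}
If $\Gamma$ has no ends, there is a realization along $\Gamma$.
\end{prop}
\begin{proof}
Consider a chain going once around $\Gamma$. By Lemma~\ref{lem:extend}, the skew map $\tilde\Pi=A_B^{-1}\Pi_YA_B$ differs from $\Pi_X$ by a flat map. It suffices to find a skew map $\Xi=(\varphi,t+s)$, with $\Xi-\id$ flat, such that $\Xi\Pi_X=\tilde\Pi\Xi$. Indeed, the realization defined by $A_B\Xi$ then closes up. Write $\Pi_X=(P,t-\theta)$ and $\tilde\Pi=(\tilde P,t-\tilde\theta)$. The equations are
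\begin{equation}\label{eq:loop}
\varphi\circ P=\tilde P\circ\varphi,\qquad s\circ P-s=\theta-\tilde\theta\circ\varphi.
\end{equation}

{\bf Case I.} $P-\id$ is flat. Then so is $P_Y-\id$. By Lemmas~\ref{lem:dulac} and~\ref{lem:PL}, both return maps are the identity. Take $s=0$. If the Dulac expansion of $\theta$ is a constant, then the same lemmas show that $\theta_X$ and $\theta_Y$ both equal this constant, and we take $\varphi=\id$. Otherwise $1/\tilde\theta'$ is tempered, and Lemma~\ref{lem:flat}(ii) solves $\tilde\theta\circ\varphi=\theta$.

{\bf Case II.} $P-\id$ is not flat. We work in the chart $\zeta$, and put
$$P_\tau=P+\tau(\tilde P-P)=\zeta+\delta_\tau(\zeta),\qquad 0\leq\tau\leq1.$$
The leading term of $\delta_\tau$ is a non-zero multiple of $\zeta$, of $1$, or of some $\zeta^le^{-\nu\zeta}$. Reversing the chain if necessary, we may assume that it is positive. Then, for large $\zeta$ and uniformly in $\tau$,
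$$\delta_\tau\geq e^{-K\zeta},\qquad P_\tau'\geq\tfrac12,\qquad |\delta_\tau^{(j)}|\leq K_j\min(1,\delta_\tau)\quad(j\geq1).$$

Composition with $P_\tau$ acts on jets of a fixed order by a matrix $1+O(\delta_\tau)$, and the inverse matrix has the same form. Put $\zeta_n=P_\tau^n(\zeta)$. Since $\sum_{i<n}\delta_\tau(\zeta_i)=\zeta_n-\zeta$, each derivative of $P_\tau^n$, as well as $1/(P_\tau^n)'$, is $O(e^{K'\zeta_n})$ with $K'$ independent of $n$. Also, an interval $[l,l+1]$ contains $O(e^{Kl})$ of the points $\zeta_n$. Consequently the series
$$v_\tau=-\sum_{n\geq0}\frac{(\tilde P-P)\circ P_\tau^n}{(P_\tau^{n+1})'}$$
converges with all its $\zeta$-derivatives, uniformly in $\tau$, and its sum is flat. It satisfies $v_\tau\circ P_\tau=P_\tau'v_\tau+\del_\tau P_\tau$. So the time one map $\varphi$ of $v_\tau\del_\zeta$ solves the first equation of \eqref{eq:loop}. By the same estimates, $s=-\sum_{n\geq0}(\theta-\tilde\theta\circ\varphi)\circ P^n$ is a flat solution of the second.
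\end{proof}

\subsection{Step 3 and the proof of Theorem~\ref{thm:main}}\label{sec:match}

Consider an open arc of $\Gamma$ without ends, bounded by ends $p_1$ and $p_2$, neither of which has type (H$'$). They may coincide. Choose a chain in this arc, with $\Sigma_i$ close to $p_i$. At an end of type (S), we take $\Sigma_i=\{y=\text{const}\}$, with parameter $x=u$. Let $A_i^\pm$ be the skew maps at $\Sigma_i$ of the sums $\Phi_\pm$ at $p_i$. At a convergent end, both symbols denote the skew map of the sum of $\hat\Phi$.

\begin{lem}\label{lem:lateral}
On a sector about the positive axis, $\Pi_YA_1^\pm=A_2^\pm\Pi_X$.
\end{lem}
\begin{proof}
By complex conjugation, it suffices to treat the sign $+$.

Suppose that $p_i$ has type (S), with integer $k_i$. The sums of $\hat\Phi$ define skew maps on all sectors $V_j$, and their differences satisfy \eqref{eq:jump}. Glue them by a partition of unity which depends only on $\arg x$, and which gives weight one to $A_i^+$ for $-\eps'\leq\arg x\leq\pi/k_i+\eps'$. We obtain a smooth skew map $\tilde A_i$ on a punctured disc, with
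$$\varphi=x+O(|x|^2),\qquad s=O(|x|^{-K}),\qquad \bar\del\tilde A_i=O\big(\exp(-c|x|^{-k_i})\big).$$
It equals $A_i^+$, and is holomorphic, on the sector just specified. If $p_i$ is convergent, these properties hold with $\tilde A_i=A_i^+$ and $k_i=1$.

Pass to the charts $\zeta=-\log x$ on both transversals. Let $E$ be either component of
$$\Pi_Y\tilde A_1-\tilde A_2\Pi_X.$$
It is a function of $\zeta$ alone. By Lemma~\ref{lem:dulac}, it is defined on some $Q_R$ and is $O(e^{K\re\zeta})$. By Cauchy's estimates, the derivatives of the passage maps satisfy bounds of the same kind. Since the passage maps are holomorphic and $P_X=\lambda\zeta+c+o(1)$, the function $\bar\del E$ has the form required in Lemma~\ref{lem:PL}, with the orders $k_1$ and $\lambda k_2$.

On the real axis, $A_i^+$ differs from the skew map of $B$ at $\Sigma_i$ by $O(x^\infty)$. By Lemma~\ref{lem:extend}, the two skew maps of $B$ intertwine the passage maps up to a flat error. So $E$ decreases faster than every exponential on the real axis. Lemma~\ref{lem:PL} shows that it vanishes there, and the identity extends to a sector by analytic continuation.
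\end{proof}

To pass from the sums to the median realizations, we need to know that square roots close to the identity are almost unique.

\begin{lem}\label{lem:root}
Let $R_1,R_2$ be holomorphic skew maps over the disc of radius $\rho$ about $x$. Suppose that $|R_i-\id|\leq\eta\leq\rho/6$ on this disc, and that $|R_1^2-R_2^2|\leq\eta'$ on the disc of radius $\rho/2$. Then
$$|R_1-R_2|(x)\leq\eta'+2\eta\cdot2^{-\lfloor\rho/6\eta\rfloor}.$$
\end{lem}
\begin{proof}
Write $R_i=\id+f_i$, let $h_i$ be the first component of $f_i$, and put $d=f_1-f_2$. Then
$$(R_1^2-R_2^2)(w)=2d(w)+\big[d(w+h_1)-d(w)\big]+\big[f_2(w+h_1)-f_2(w+h_2)\big].$$
Let $\|d\|_l$ be the supremum of $|d|$ over the disc of radius $l$, where $l+3\eta\leq\rho/2$. By Cauchy's estimates, each bracket is at most $\frac12\|d\|_{l+3\eta}$ on this disc. Hence $\|d\|_l\leq\frac12\eta'+\frac12\|d\|_{l+3\eta}$. Iterate this inequality $\lfloor\rho/6\eta\rfloor$ times.
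\end{proof}

\begin{prop}\label{prop:match}
Let $A_i$ be the skew map at $\Sigma_i$ of the realization chosen at $p_i$ in Step~1. We can arrange that
$$\Pi_YA_1=A_2\Pi_X,$$
by changing at most one of the two realizations, and without changing its skew map on the other side of its end.
\end{prop}
\begin{proof}
Put $T_i=(A_i^+)^{-1}A_i^-$. Lemma~\ref{lem:lateral} gives
\begin{equation}\label{eq:T}
T_1=\Pi_X^{-1}T_2\Pi_X.
\end{equation}
At an end of type (S), let $[\gamma]$ be the skew map which represents the symmetry $F_X^{-1}S_\gamma F_X$ of $X$ in the coordinates $\kappa_X$. The assignment $\gamma\mapsto[\gamma]$ is multiplicative and injective on $G$, and $T_i=[\chi_i]$.

If one of the ends is convergent, then $T_1=T_2=\id$ by \eqref{eq:T}. Hence $\chi_i=\id$ at an end of type (S), so $A_i=A_i^+$ at both ends. The assertion is then Lemma~\ref{lem:lateral}.

Assume from now on that both ends have type (S). For real $x>0$ on $\Sigma_1$, put
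$$\epsilon_1=e^{-|z_1(x)|},\qquad \epsilon_2=e^{-|z_2(P_X(x))|}.$$
Each $-\log\epsilon_i$ is asymptotic to a positive multiple of a negative power of $x$. On a node side, let $\gamma_i=\chi_i^{1/2}$. On a saddle side, let $\gamma_i\in G$ be the Taylor polynomial of $\chi_i^{1/2}$ of degree $n+2$, where $n$ is arbitrary. Put
$$R_1=[\gamma_1],\qquad R_2=\Pi_X^{-1}[\gamma_2]\Pi_X.$$

Consider the disc of radius $\rho=x^K$ about $x$. We take $K$ so large that $z_1$ and $z_2\circ P_X$ vary by $o(1)$ on it. The formula for $S_\gamma$ shows that $R_i-\id$ is bounded on this disc by $\epsilon_i$ times a power of $1/x$. Hence $|R_i-\id|\leq\eta=\exp(-x^{-\nu})$, for some $\nu>0$. The same formula and \eqref{eq:T} give
\begin{equation}\label{eq:approx}
R_i^2=T_1+O(\epsilon_i^n),\qquad A_i=A_i^+[\gamma_i]+O(\epsilon_i^n).
\end{equation}
The first estimate holds on the disc, and the second at the real point of $\Sigma_i$ corresponding to $x$. On a node side, both errors are zero. Note also that the last term in Lemma~\ref{lem:root} is $O(\exp(-x^{-N}))$ for every $N$.

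{\bf Case I.} Both ends are node sides. Then $R_1^2=R_2^2$. The difference $R_1-R_2$ is holomorphic and bounded on a sector about the positive axis. By Lemma~\ref{lem:root}, it is $O(\exp(-x^{-N}))$ on this axis for every $N$. So it vanishes, by Lemma~\ref{lem:half} applied in a variable $w=x^{-l}-R'$ with $l$ large. Therefore
$$\Pi_YA_1=\Pi_YA_1^+R_1=A_2^+\Pi_XR_2=A_2\Pi_X.$$

{\bf Case II.} At least one end is a saddle side. Number the ends so that $p_1$ is a saddle side. If both are saddle sides, we also require that $\epsilon_2=O(\epsilon_1^c)$ for some $c>0$. This is possible because of the asymptotics of $\log\epsilon_i$.

By \eqref{eq:approx} and Lemma~\ref{lem:root}, we have $R_1-R_2=O(\epsilon_1^{cn})$ on the real axis, with $c>0$ independent of $n$. The computation of Case~I now holds up to an error of this size times a power of $1/x$. Since $n$ is arbitrary, the real tempered skew map
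$$\Xi=A_1^{-1}\Pi_Y^{-1}A_2\Pi_X$$
satisfies $\Xi-\id=O(\epsilon_1^\infty)$.

Let $J$ be the skew map defined near $\Sigma_1$ by $(I,t)\circ F_X=J\kappa_X$. Its first component is $e^{-z_1(x)}$ times a smooth unit. Hence $|I|$ is comparable to $\epsilon_1$, and all derivatives of $J$ and $J^{-1}$ are bounded by powers of $1/|I|$. The map $\gamma=J\Xi J^{-1}$ is defined for $I$ of one sign. It is tempered in $I$, and $\gamma-\id=O(|I|^\infty)$. By Lemma~\ref{lem:flat}(i), it extends smoothly by the identity to $I$ of the other sign.

Replace $\beta$ by $\beta\gamma$ at $p_1$. The resulting map $F_Y^{-1}S_{\beta\gamma}F_X$ is still a realization. Its skew map at $\Sigma_1$ is $A_1\Xi$, which satisfies the required equation. On the transversal on the other side of $p_1$, the function $I$ has the opposite sign, so nothing changes there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
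By Proposition~\ref{prop:loop}, we may assume that there are ends. They form a finite union of points and closed dicritical edges, so their complement in $\Gamma$ is a finite, possibly empty, union of open arcs. Step~1 gives realizations along all ends except those of type (H$'$). In each open arc, choose a chain with transversals close to the two ends.

If neither end of the arc has type (H$'$), we apply Proposition~\ref{prop:match}. The changes made for different arcs do not interfere. Lemma~\ref{lem:extend} then gives a realization along the chain which agrees with those at both ends. If exactly one end has type (H$'$), we extend the realization from the other end along the chain. If both have type (H$'$), we extend any admissible skew map. Finally, Lemma~\ref{lem:free} fills in the remaining arcs around the points of type (H$'$).

Adjacent pieces have the same skew map, and hence the same germ, at their common endpoint. So they define a realization $\Phi$ along $\Gamma$. Since $B^{-1}\Phi-\id$ is flat along $\Gamma$, the map $\Phi$ descends to a smooth germ at $0\in\R^2$, with Taylor series $\hat\Phi$ and with $\Phi^*Y=X$.
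\end{proof}

\section{Orbital equivalence and the center problem}

A formal unit $\hat U$ cannot in general be removed by an analytic change of time. So the orbital statement is not a formal consequence of Theorem~\ref{thm:main}. We obtain it by keeping only the first components of the skew maps.

\subsection{Formal orbital equivalences}

\begin{thm}\label{thm:orb}
Let $X$ and $Y$ be germs of real analytic vector fields with an isolated zero at $0\in\R^2$. Suppose that $\hat\Phi^*Y=\hat UX$, for a formal diffeomorphism $\hat\Phi$ and a formal unit $\hat U$. Then $\Phi^*Y=UX$ for some smooth germs $\Phi$ and $U$ with Taylor series $\hat\Phi$ and $\hat U$.
\end{thm}
\begin{proof}
We use the notation of Section~\ref{sec:setup}. Let $U_0$ be smooth, with Taylor series $\hat U$. By an \emph{orbital realization} we mean a smooth germ $\Phi$ such that $B^{-1}\Phi-\id$ is flat and $\Phi^*Y$ is parallel to $X$. Since $|X|^{-2}$ is tempered, we then have $\Phi^*Y=UX$ with $U-U_0$ flat. So it suffices to construct an orbital realization along $\Gamma$.

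Near a regular point of the foliation, two orbital realizations which induce the same map on leaves differ by a flow along the leaves with flat time function. Cutting off this function patches them together. So we only need to match the induced maps on leaves. On a transversal, these are the first components $\varphi$ of the skew maps.

At an end of type (T), (N) or (W), we use Lemma~\ref{lem:factor}. Let $\Theta$ be the sum of $\hat\Theta$, and let $h$ be smooth with expansion $\hat h$ along $\Gamma$. Then $\Theta\circ\Fl_{X_0}^h$ is an orbital realization. Its map on leaves is that of $\Theta$, and is analytic. Along a dicritical edge these maps agree, because the edge is transverse to the leaves and every orbital realization fixes it pointwise.

At an end of type (S), the series $\hat\Theta$ is a summable conjugacy from $X_0$ to $Y_0$. Apply to it the construction of median realizations in Section~\ref{sec:ends}, with $X_*=Z$, $\hat F_X=\hat N_X$ and $\hat F_Y=\hat N_Y$. This gives a smooth conjugacy $\Theta_\beta$ from $X_0$ to $Y_0$, and $\Theta_\beta\circ\Fl_{X_0}^h$ is an orbital realization. The maps on leaves induced by the sums of $\hat\Theta$ satisfy \eqref{eq:jump}. Their expansion is the first component of $A_B$, because $\Fl_{X_0}^{\hat h}$ preserves first integrals.

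The maps $P_X$ and $P_Y$ depend only on the analytic foliations. Therefore the proofs of Lemma~\ref{lem:lateral} and Proposition~\ref{prop:match}, read for first components only, give $P_Y\varphi_1=\varphi_2P_X$ along each chain between two ends which are not of type (H$'$).

The proofs of Lemmas~\ref{lem:extend} and~\ref{lem:free} apply to the smooth field $U_0X$ in place of $X$, since $B^*Y-U_0X$ is flat. We use them with the prescribed first components, and with the second components of $A_B$. They give orbital realizations along the chains and around the points of type (H$'$), as in the proof of Theorem~\ref{thm:main}. If there are no ends, we need only the first equation of \eqref{eq:loop}, which was solved in Proposition~\ref{prop:loop} using only the return maps; in Case~I we take $\varphi=\id$.

In all cases, adjacent pieces induce the same map on leaves, and we patch them as above.
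\end{proof}

\subsection{Remarks on the center problem}

An isolated zero is a \emph{center} if all nearby orbits are closed and surround it. It is \emph{monodromic} if the nearby orbits turn around it, so that a first return map is defined.

\begin{cor}\label{cor:center}
Let $X$ be an analytic germ with an isolated zero at $0\in\R^2$, and let $Y$ be an analytic germ with $\hat\Phi^*Y=\hat UX$.
\begin{enumerate}
\item[(i)] If $X$ is a center, so is $Y$.
\item[(ii)] If $\hat U(0)>0$ and $X$ is Lyapunov stable, or asymptotically stable, then so is $Y$.
\item[(iii)] If $\hat U=1$ and $X$ is a center, then the period functions of $X$ and $Y$ correspond under a smooth diffeomorphism of $(\R^2,0)$.
\end{enumerate}
\end{cor}
\begin{proof}
The congruence $Y_0\equiv X_0$ of Section~\ref{sec:setup} shows that the zero of $Y$ is isolated. Now apply Theorems~\ref{thm:orb} and~\ref{thm:main}.
\end{proof}

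The finiteness theorem of \'Ecalle \cite{Ec} and Ilyashenko \cite{Il} implies that an analytic monodromic singular point is either a center, or is asymptotically stable in exactly one direction of time. We use this theorem only in the following corollary.

\begin{cor}
An analytic monodromic singular point which is formally orbitally reversible is a center. More precisely, it suffices that $\hat\Phi^*X=\hat UX$ for some $\hat\Phi$ and some $\hat U$ with $\hat U(0)<0$.
\end{cor}
\begin{proof}
By Corollary~\ref{cor:center}(ii), $X$ is asymptotically stable if and only if $-X$ is. This excludes the second alternative.
\end{proof}

\section{Higher dimensions}

Adding a rotation to an elliptic sector produces an exponentially small invariant which formal conjugacies do not preserve. We use coordinates $(x,\xi,w)\in\R\times\C\times\R^{n-3}$.

\begin{thm}\label{thm:three}
Let $n\geq3$, let $X$ be the vector field
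$$\dot x=x^2-|\xi|^2,\qquad \dot\xi=(2x+i)\xi,\qquad \dot w=w,$$
and let $Y=X/(1+\re\xi)$. Then $X$ and $Y$ have an isolated zero at the origin, and are formally conjugate, but are not $C^2$ conjugate.
\end{thm}
\begin{proof}
The origin is the only zero of $X$. The derivation $X$ preserves $\C[[x,|\xi|^2]]$ and raises degrees on it. So there is a series $\hat h$ in this ring with $(i+2x+X)\hat h=1$. Then $\hat f=\re(\xi\hat h)$ satisfies $X\hat f=\re\xi$. By \eqref{eq:shift}, we have $(\Fl_X^{\hat f})^*X=Y$.

Up to translation of time, the non-constant orbits of $X$ which tend to the origin in both directions are
$$x=\frac{-t}{t^2+b^2},\qquad \xi=\frac{be^{i(t+\vartheta)}}{t^2+b^2},\qquad w=0,$$
with $b>0$ and $\vartheta\in\R$. For any choice of the origin of time, $t+1/x$ has the same finite limit at both ends of such an orbit.

Take $\vartheta=0$ and $b$ large, so that the orbit stays close to the origin. It is also an orbit of $Y$, with time $s=t+\int_0^t\re\xi\,dt$. Since
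$$\int_{-\infty}^\infty\frac{b\cos t}{t^2+b^2}\,dt=\pi e^{-b},$$
we find that
\begin{equation}\label{eq:limits}
s+1/x\longrightarrow\pm\tfrac12\pi e^{-b}\qquad\text{as }s\to\pm\infty.
\end{equation}

Suppose that $\Phi^*X=Y$ for a $C^2$ diffeomorphism $\Phi$. Then $D\Phi(0)$ commutes with the common linear part of $X$ and $Y$. So the linear part of $x\circ\Phi$ is $\alpha x$, with $\alpha\neq0$. Along our orbit $\xi=O(x^2)$, and hence $x\circ\Phi=\alpha x+\beta x^2+o(x^2)$, with the same $\beta$ at both ends. Thus
$$s+\frac1{x\circ\Phi}=s+\frac1{\alpha x}-\frac\beta{\alpha^2}+o(1).$$
The image of the orbit is an orbit of $X$ with time $s$, so this expression has the same finite limit at both ends. By \eqref{eq:limits}, finiteness forces $\alpha=1$. The two limits then differ by $\pi e^{-b}$, which is a contradiction.
\end{proof}

\end{document}
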